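\documentclass[a4paper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\Wass}{Wass}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\arsinh}{arsinh}

\title{Weierstrass points of Riemann surfaces of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

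\begin{abstract}
A closed Riemann surface of genus $g\geq 2$ has $g^3-g$ Weierstrass points, counted with their weights. We prove a local form of this count, valid on every surface. A region bounded by $b$ curves of total hyperbolic length $\ell$ contains the same proportion of the Weierstrass points as of the hyperbolic area, up to an error $C(b+\ell)/g$, where $C$ is an absolute constant. We deduce that the Weierstrass points of a projective curve of degree $n$ are distributed like its curvature, up to an error $C\sqrt{n/g}$. This error tends to zero along every sequence of smooth plane curves or complete intersections of growing genus. We also find the limit distribution for Fermat curves, for dynatomic curves and, in the mean, for random curves on a projective surface.
\end{abstract}

\section*{Introduction}

Let $X$ be a closed Riemann surface of genus $g\geq2$. Its Weierstrass points are the zeros of the Wronskian of a basis of holomorphic $1$-forms, and the weight $w(x)$ of such a point is the order of the zero. By a formula of Hurwitz, the weights add up to $g^3-g$.
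\begin{center}
\emph{Where do these $g^3-g$ points lie when the genus is large?}
\end{center}
On a hyperelliptic surface they are the critical points of the double covering of the sphere. On other surfaces they are rarely explicit and, as far as we know, the question has remained open even for smooth plane curves. We approach it by comparing the two probability measures
$$\W_X=\frac1{g^3-g}\sum_{x\in X}w(x)\delta_x\qquad\text{and}\qquad\mu_X=\frac{dA}{4\pi(g-1)},$$
where $dA$ is the area form of the conformal metric of curvature $-1$. Our main result is a local Hurwitz formula, which requires no assumption on $X$.

\begin{thm}\label{local}
There is an absolute constant $C$ with the following property. Let $X$ be a closed Riemann surface of genus $g\geq2$, and let $Y\subset X$ be a Borel set whose boundary is the union of $b$ closed piecewise smooth curves of total hyperbolic length $\ell$. Then
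$$\big|\W_X(Y)-\mu_X(Y)\big|\leq C\,\frac{b+\ell}{g}.$$
\end{thm}

For instance, a subsurface $Y$ with geodesic boundary carries the weight $-\chi(Y)\,g(g+1)/2+O(g^2(b+\ell))$. The theorem gives an asymptotic formula whenever $b+\ell$ is small compared with the area of $Y$. It does not give one when the two are comparable, and in that range $\W_X$ and $\mu_X$ can really differ, see Remark \ref{sharp}.

The proof rests on a doubling inequality for Wronskians, Proposition \ref{doubling}. If every element of an $r$-dimensional space of holomorphic functions grows by a factor at most $e^N$ from a disc to a larger one, then the Wronskian grows by a factor at most $e^{120rN}$. The order $rN$ is optimal.

To treat projective curves, let $u:X\to\CP^m$ be a non-constant holomorphic map of degree $n=\deg u^*\mathcal O(1)$. It defines a probability measure $T_u$ on $X$, see Definition \ref{curv}. If $m=1$, then $T_u$ is the empirical measure of the critical points of $u$. If $u$ is an embedding, then $T_u$ has density proportional to $4-K$ with respect to the area induced by the Fubini--Study metric, where $K$ is the Gauss curvature. We denote by $\beta_X=\frac{i}{2g}\sum_j\omega_j\wedge\bar\omega_j$ the Bergman measure, where $(\omega_j)$ is an orthonormal basis of holomorphic $1$-forms. Finally, $\Wass(\nu,\nu')$ is the Wasserstein distance on $\CP^m$, that is, the supremum of $\int\varphi\,d(\nu-\nu')$ over the $1$-Lipschitz functions $\varphi$.

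\begin{thm}\label{projective}
There is an absolute constant $C$ such that, for every closed Riemann surface $X$ of genus $g\geq2$ and every non-constant holomorphic map $u:X\to\CP^m$ of degree $n$,
$$\Wass(u_*\W_X,u_*T_u)\leq C\sqrt{n/g}.$$
The same bound holds with $\mu_X$ or $\beta_X$ in place of $T_u$.
\end{thm}

Thus the hyperelliptic picture persists for all branched coverings of the sphere with $n=o(g)$: the images of the Weierstrass points are distributed like the critical values. For a smooth plane curve of degree $n$ the error is $O(n^{-1/2})$. For a smooth complete intersection of multidegree $(d_i)$ one has $2g-2=n(s-2)$ and $n\leq2^s$, where $s=\sum(d_i-1)$. The error then tends to zero as soon as $g\to\infty$, even if $m$ varies.

When the distribution of the critical points is known, Theorem \ref{projective} gives an explicit limit.

\begin{thm}\label{families}
The following weak limits hold as $k\to\infty$.
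\begin{enumerate}
\item If $X_k$ is the Fermat curve $x_0^k+x_1^k+x_2^k=0$, then $\W_{X_k}$ converges to the Haar measure of the torus $\{|x_0|=|x_1|=|x_2|\}\subset\CP^2$.
\item Let $M$ be a smooth projective surface and $L$ a Hermitian holomorphic line bundle on $M$ with positive curvature $\omega$. If $X_k$ is the zero set of a random section of $L^k$, Gaussian for the $L^2$-product defined by the metric and by $\omega^2$, then $\mathbb E[\W_{X_k}]$ converges to $\omega^2/\int_M\omega^2$.
\item If $X_k$ is the dynatomic curve of pairs $(c,z)$ such that $z$ has period $k$ under $z\mapsto z^2+c$, then $c_*\W_{X_k}$ converges to the harmonic measure of the Mandelbrot set.
\end{enumerate}
\end{thm}

Here is the idea behind the doubling inequality. The upper bound for the Wronskian $W$ is elementary, and the task is to find one point $x$ at which $W$ is not too small. The number $|W(x)|$ is the product of the singular values of the map which sends a function to its first $r$ Taylor coefficients at $x$. For spaces of polynomials, a formula of Karp and Purbhoo \cite{KP} controls this map in terms of the zeros of the Wronskian. A single Taylor approximation is not enough, since an error as small as $W$ would require too high a degree. We therefore estimate the singular values separately, using for the $q$-th smallest one an approximation of degree about $N(1+\log(r/q))$.

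\medskip

The distribution of Weierstrass points has mostly been studied on a fixed curve, for line bundles of growing degree. In that setting Olsen \cite{Ol} proved density, and Mumford and Neeman \cite{Mu,Ne} proved equidistribution with respect to $\beta_X$; see \cite{Am,Ri} for non-Archimedean and tropical versions. For the ordinary Weierstrass points, the weights of special points have been studied on Fermat curves \cite{Ro,HL} and on cyclic coverings \cite{To}. Their limits in degenerating families of fixed genus are studied in \cite{EH,EM,AGR}. The counting formula of Amini, Gierczak and Richman \cite{AGR} consists of a topological term and a boundary term, and Theorem \ref{local} is a counterpart of it for a single smooth surface.

The idea of extracting analytic estimates from the formula of \cite{KP} appears in the work of Eremenko and Zhang \cite{EZ} on entire curves. Lower bounds for Wronskians, proved by induction on the number of functions, are given in \cite{EXZ}; here it is essential that the exponent be linear in this number. We pass from the doubling inequality to the distribution of zeros by a standard route: subharmonicity gives an integral estimate for the logarithm, which is then inserted in the Poincar\'e--Lelong formula. This is done in \cite{SZZ} for random sections and in \cite{An} for the Wronskian of two random sections.

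\medskip

Section \ref{framework} introduces the measures to be compared and a partition of unity adapted to the hyperbolic metric. Section \ref{estimates} contains the doubling inequality and the resulting bound for the gradient of the logarithm of a Wronskian. The three theorems are deduced in Section \ref{proofs} from an estimate which holds for arbitrary linear series.

\section{Framework and measures on a Riemann surface}\label{framework}

The letter $C$ denotes a positive absolute constant, whose value may change from line to line. On $X$, distances, gradients and the Laplacian $\Delta=\operatorname{div}\nabla$ refer to the hyperbolic metric, and $B(x,t)$ is a closed ball. We identify divisors with atomic measures, and a function $f$ with the measure $f\,dA$. In $\C$, we denote by $D(x,t)$ the closed disc of centre $x$ and radius $t$, and we write $D(t)=D(0,t)$ and $\|f\|_t=\sup_{D(t)}|f|$.

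\subsection{Linear series and Wronskians}

We normalize the Wronskian of $r$ functions of one complex variable by
$$\Wr(f_1,\dots,f_r)=\det\big(f_i^{(k)}/k!\big)_{1\leq i\leq r,\ 0\leq k<r}.$$
It satisfies $\Wr(hf_1,\dots,hf_r)=h^r\Wr(f_1,\dots,f_r)$.

\begin{defn}
Let $L$ be a line bundle of degree $d$ on $X$ and $V\subset H^0(X,L)$ a subspace of dimension $r\geq2$. The \emph{ramification divisor} $R_V$ is the divisor of zeros of the Wronskian of a basis of $V$, computed in local coordinates and local trivializations.
\end{defn}

Note that $r\leq d+1\leq2d$. Fix a basis $s_1,\dots,s_r$ of $V$ and a non-zero section $s_0\in V$, with divisor $E$. Then
$$W_V=\Wr(s_1/s_0,\dots,s_r/s_0)\,dz^{r(r-1)/2}$$
is a non-zero meromorphic section of $K_X^{r(r-1)/2}$ with divisor $R_V-rE$. In particular,
\begin{equation}\label{plucker}
\deg R_V=rd+r(r-1)(g-1).
\end{equation}
For $V=H^0(X,K_X)$ we have $r=g$, $d=2g-2$ and $R_V=(g^3-g)\W_X$.

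\begin{prop}\label{PL}
Let $\|W_V\|$ be the pointwise hyperbolic norm of $W_V$, and set $\nu_V=R_V-rE-\frac{r(r-1)}{4\pi}dA$. For every Lipschitz function $\chi$ on $X$,
$$\int_X\chi\,d\nu_V=-\frac1{2\pi}\int_X\big\langle\nabla\chi,\nabla\log\|W_V\|\big\rangle\,dA.$$
\end{prop}

\begin{proof}
Since the curvature is $-1$, the Poincar\'e--Lelong formula reads $\Delta\log\|W_V\|=2\pi\nu_V$. This gives the identity for smooth $\chi$. A Lipschitz function is a uniform limit of smooth functions whose gradients converge boundedly almost everywhere. As $\nabla\log\|W_V\|$ is integrable, the identity passes to the limit.
\end{proof}

\subsection{Critical points and curvature}

We normalize the Fubini--Study metric of $\CP^m$ so that lines have area $\pi$; the diameter is then $\pi/2$. Let $u:X\to\CP^m$ be a non-constant holomorphic map of degree $n$. If $F$ is a local holomorphic lift of $u$ to $\C^{m+1}\setminus\{0\}$, the pulled-back metric is $|F\wedge F'|^2|F|^{-4}|dz|^2$. We write it as $\eta$ times the hyperbolic metric. The function $\eta\geq0$ is smooth, has finitely many zeros, and satisfies $\int_X\eta\,dA=\pi n$.

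\begin{defn}\label{curv}
We denote by $\kappa_u$ the positive measure on $X$ given locally by $\frac1{2\pi}\Delta\log|F\wedge F'|$, and we set $T_u=\kappa_u/\kappa_u(X)$.
\end{defn}

This does not depend on the lift or on the coordinate. Since $\Delta\log|F|=2\eta$, the function $v=\frac12\log\eta$ satisfies
\begin{equation}\label{bochner}
\Delta v=2\pi\kappa_u-(1+4\eta)\,dA.
\end{equation}
Hence $\kappa_u(X)=2g-2+2n$. For $m=1$ the measure $\kappa_u$ is the divisor of critical points of $u$. For an embedding, \eqref{bochner} gives $2\pi\kappa_u=(4-K)\eta\,dA$.

\begin{rem}\label{crofton}
Let $\mathfrak p:\CP^m\dashrightarrow\CP^1$ be the linear projection defined by a uniformly chosen orthonormal pair of linear forms $(l_0,l_1)$. The unitary group is transitive on decomposable bivectors of norm one. So the mean of $\log|(l_0\wedge l_1)(F\wedge F')|$ equals $\log|F\wedge F'|$ plus a constant. Almost surely $\mathfrak p\circ u$ has degree $n$. Taking Laplacians, we find that $T_u$ is the mean of the measures $T_{\mathfrak p\circ u}$.
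\end{rem}

\begin{prop}\label{curvature}
We have $\Wass(u_*T_u,u_*\mu_X)\leq C\sqrt{n/g}$.
\end{prop}

\begin{proof}
Consider the smooth function $h=\frac12\log(1+\eta)$. Away from the zeros of $\eta$, equation \eqref{bochner} gives
$$\Delta h=\frac{\eta}{1+\eta}\Delta v+\frac{2\eta|\nabla v|^2}{(1+\eta)^2}\geq-4\eta+\frac{2\eta|\nabla v|^2}{(1+\eta)^2}.$$
Since $\Delta h$ has integral zero, it follows that
$$\int_X|\Delta h|\,dA\leq8\pi n\qquad\text{and}\qquad\int_X\frac{\eta|\nabla v|^2}{(1+\eta)^2}\,dA\leq2\pi n.$$
Let $\varphi$ be a $1$-Lipschitz function on $\CP^m$. After adding a constant, we may assume that $|\varphi|\leq1$. The function $\chi=\varphi\circ u$ satisfies $|\nabla\chi|\leq\sqrt\eta$. We write $v=h+(v-h)$ and note that $\nabla(v-h)=\nabla v/(1+\eta)$. Integration by parts and the Cauchy--Schwarz inequality give
$$\Big|\int_X\chi\,\Delta v\Big|\leq8\pi n+\int_X\frac{\sqrt\eta\,|\nabla v|}{1+\eta}\,dA\leq C\big(n+\sqrt{ng}\big).$$
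By \eqref{bochner}, the measure $2\pi(2g-2+2n)(T_u-\mu_X)$ is the sum of $\Delta v$ and of $4\eta\,dA-4\pi n\mu_X$. The latter has total variation at most $8\pi n$. Therefore
$$\Big|\int_X\chi\,d(T_u-\mu_X)\Big|\leq C\,\frac{n+\sqrt{ng}}{n+g}\leq C\sqrt{n/g}.\qedhere$$
\end{proof}

\subsection{A partition of unity}\label{secpart}

Let $X_0=\{x\in X:\inj(x)\geq1/2\}$ be the thick part of $X$, and set $\delta=1/150$. For $x\in X_0$, choose a universal covering $\varpi$ of $X$ by the unit disc with $\varpi(0)=x$. We call $z\mapsto\varpi(z/100)$ a \emph{standard chart} at $x$. It is injective near $D(11)$, the image of $D(1)$ contains $B(x,3\delta)$, and the metric reads $\rho^2|dz|^2$ with $\rho=200/(100^2-|z|^2)$.

For the thin part we use the collar theorem \cite[Theorems 4.1.1 and 4.1.6]{Bu}. There are at most $3g-3$ simple closed geodesics of length at most $2\arsinh1$. They have pairwise disjoint collars, which contain all the points where $\inj\leq\arsinh1$. In the collar of a geodesic of length $l$, the points at distance $t>0$ from the geodesic form two circles of length $l\cosh t$, on which $\sinh(\inj)=\sinh(l/2)\cosh t$.

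Each component $\A$ of $X\setminus X_0$ is therefore an annulus bounded by two such circles, of length at most $2\sinh(1/2)$. The injectivity radius is $1$-Lipschitz and $1/2+1/3<\arsinh1$. So the closed $1/3$-neighbourhoods of these annuli stay in their collars, are pairwise disjoint, and have area at most $C$.

\begin{prop}\label{cells}
There are compact sets $S_i\subset X$, called \emph{cells}, and Lipschitz functions $\chi_i\geq0$ with $\sum_i\chi_i=1$ and $\chi_i=0$ outside $S_i$, such that the following holds.
\begin{enumerate}
\item[(a)] There are at most $Cg$ cells. For $0\leq t\leq\delta$, the closed $t$-neighbourhood $S_i^t$ of $S_i$ is a smooth disc or annulus of area at most $C$. Each point lies in at most $C$ of the sets $S_i^\delta$.
\item[(b)] A connected curve of length $\ell$ meets at most $C(1+\ell)$ cells. Each cell meets at most $C$ cells.
\item[(c)] We have $|\nabla\chi_i|\leq C$, and $\nabla\chi_i$ vanishes outside a union of at most $C$ balls $B(x,3\delta)$ with $x\in X_0$.
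\end{enumerate}
\end{prop}

\begin{proof}
Choose a maximal $\delta$-separated subset $\{x_j\}$ of $X_0$. The cells are the balls $B(x_j,2\delta)$ and the closures of the annuli $\A$. The balls $B(x_j,\delta/3)$ are embedded and pairwise disjoint. Comparing areas, we see that there are at most $Cg$ points $x_j$, and at most $C$ of them in any ball of radius $1$. This proves (a).

An arc of length at most $1/2$ meets at most $C$ of the balls and at most one of the annuli, which gives the first part of (b). If $B(x_j,2\delta)$ meets $\overline\A$, then it meets $\partial\A$, because $x_j\notin\A$. Since $\partial\A$ has bounded length, the second part of (b) follows.

To the two kinds of cells we attach the functions
$$\max\big(0,\,2-\dist(\cdot,x_j)/\delta\big)\qquad\text{and}\qquad\min\big(1,\,\dist(\cdot,X\setminus\A)/\delta\big).$$
Call them $\psi_i$, and let $\Psi$ be their sum. Consider a point at distance $t$ from $X_0$. If $t\geq\delta$, an annulus contributes $1$ to $\Psi$ at this point. If $t<\delta$, the annuli contribute $t/\delta$ and some ball contributes at least $1-t/\delta$. Hence $\Psi\geq1$, and by (a) the functions $\chi_i=\psi_i/\Psi$ satisfy $|\nabla\chi_i|\leq C$. The function $\chi_i$ attached to $\A$ is locally constant outside the balls $B(x_j,2\delta)$ which meet $\overline\A$. This proves (c).
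\end{proof}

\section{Wronskians and doubling estimates}\label{estimates}

\subsection{Spaces of polynomials}

Let $U$ be an $r$-dimensional space of polynomials with basis $f_1,\dots,f_r$. For a set $I=\{k_0<\dots<k_{r-1}\}$ of non-negative integers, we put
$$\Wr_I=\det\big(f_i^{(k_j)}/k_j!\big)_{i,j}.$$
We denote by $\lambda(I)$ the partition with parts $k_j-j$, and by $|\lambda(I)|$ the sum of these parts. The Wronskian $\Wr$ corresponds to $I_0=\{0,\dots,r-1\}$ and to the empty partition.

\begin{thm}[Karp--Purbhoo, {\cite[Theorem 1.3(v)]{KP}}]\label{KPthm}
Suppose that $\Wr$ is proportional to $(z+z_1)\cdots(z+z_p)$. For a partition $\lambda$, with irreducible character $\chi^\lambda$, consider the element
$$\beta^\lambda=\sum_{\substack{Z\subset\{1,\dots,p\}\\ \#Z=|\lambda|}}\ \prod_{i\notin Z}z_i\ \sum_{\sigma\in\mathfrak S_Z}\chi^\lambda(\sigma)\,\sigma$$
of the group algebra of $\mathfrak S_p$. In some irreducible representation of $\mathfrak S_p$, the elements $\beta^{\lambda(I)}$ have a common eigenvector whose eigenvalues are the numbers $k_0!\cdots k_{r-1}!\,\Wr_I(0)$, up to a non-zero factor independent of $I$.
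\end{thm}

We use this theorem only through the following inequality; estimates of the same kind are derived in \cite{EZ}.

\begin{prop}\label{minors}
Suppose that $\Wr(x)\neq0$, and let $H(x)=\sum_a|x-a|^{-1}$, where $a$ runs over the zeros of $\Wr$, with multiplicity. Then, for every $I$,
$$\left|\frac{\Wr_I(x)}{\Wr(x)}\right|\leq\frac{H(x)^{s}}{s!},\qquad\text{where } s=|\lambda(I)|.$$
\end{prop}

\begin{proof}
After a translation we may assume that $x=0$. Write $\lambda=\lambda(I)$, and equip the representation with an invariant Hermitian product. The operator $\sum_{\sigma\in\mathfrak S_Z}\chi^\lambda(\sigma)\sigma$ is $s!/\chi^\lambda(1)$ times an orthogonal projection. Since $\beta^\emptyset=z_1\cdots z_p$, Theorem \ref{KPthm} gives
$$\frac{\prod_jk_j!}{\prod_jj!}\left|\frac{\Wr_I(0)}{\Wr(0)}\right|\leq\frac{s!}{\chi^\lambda(1)}\sum_{\#Z=s}\ \prod_{i\in Z}\frac1{|z_i|}\leq\frac{s!}{\chi^\lambda(1)}\cdot\frac{H(0)^s}{s!}.$$
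By the Frobenius dimension formula and the inequality $k_j-k_i\geq j-i$,
$$\frac{s!}{\chi^\lambda(1)}=\frac{\prod_jk_j!}{\prod_{i<j}(k_j-k_i)}\leq\frac{\prod_jk_j!}{\prod_jj!}.$$
The two displays together prove the proposition.
\end{proof}

\subsection{The doubling inequality}

\begin{prop}\label{doubling}
Let $V$ be a space of dimension $r\geq2$ of functions holomorphic near $D(9)$. Suppose that $\|f\|_9\leq e^N\|f\|_1$ for every $f\in V$. Then the Wronskian $W$ of any basis of $V$ satisfies
$$\|W\|_8\leq e^{120\,rN}\,\|W\|_1.$$
\end{prop}

\begin{proof}
Some non-zero $f\in V$ vanishes to order at least $r-1$ at $0$. By the Schwarz lemma, $N\geq(r-1)\log9\geq r\geq2$. Rounding $N$ up therefore multiplies it by at most $3/2$. So it suffices to prove the inequality with $78$ in place of $120$ when $N$ is an integer.

Let $\|f\|_*$ be the quadratic mean of $f$ on the circle of radius $2$. Expanding $f$ in a power series, we get $\|f\|_1\leq2\|f\|_*\leq2\|f\|_9$. The Hermitian norm $|f|=2e^N\|f\|_*$ on $V$ thus satisfies
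\begin{equation}\label{norms}
\|f\|_9\leq|f|\leq e^{3N}\|f\|_1.
\end{equation}
A change of basis multiplies $W$ by a constant, so we may use an orthonormal basis.

Denote by $j_x^kf\in\C^k$ the vector of the first $k$ Taylor coefficients of $f$ at $x$. By Parseval's identity,
\begin{equation}\label{parseval}
|j^k_xf|\leq\sup_{D(x,1)}|f(z)|.
\end{equation}
Let $\sigma_1(x)\leq\dots\leq\sigma_r(x)$ be the singular values of $j_x^r:V\to\C^r$. Their product is $|W(x)|$. By \eqref{norms} and \eqref{parseval}, they are at most $1$ for $x\in D(8)$, so that $\|W\|_8\leq1$. It remains to find $x\in D(1)$ with $|W(x)|\geq e^{-78rN}$.

\medskip\noindent\textbf{Step 1: long jets.}
Set $J=4N$, so that $J\geq r$. Let $x\in D(1)$, and let $f\in V$ have norm $|f|=1$. The $k$-th Taylor coefficient of $f$ at $x$ is at most $8^{-k}$ in modulus, and $D(1)\subset D(x,2)$. Hence
$$e^{-3N}\leq\|f\|_1\leq2^J|j_x^Jf|+\tfrac43\,4^{-J}\leq16^N|j_x^Jf|+\tfrac19\,e^{-3N}.$$
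It follows that
\begin{equation}\label{long}
|j_x^Jf|\geq e^{-6N}|f|\qquad\text{for all } f\in V \text{ and } x\in D(1).
\end{equation}

For an integer $M\geq7N$, let $\tau_Mf$ be the sum of the terms of degree less than $M$ in the Taylor series of $f$ at $0$. Then $\|f-\tau_Mf\|_2\leq\frac97(\frac29)^M|f|\leq e^{-M}|f|$. By \eqref{parseval} and \eqref{long}, for $x\in D(1)$ we have
\begin{equation}\label{trunc}
|j_x^J(f-\tau_Mf)|\leq e^{-M}|f|\qquad\text{and}\qquad|j_x^J\tau_Mf|\geq e^{-7N}|f|.
\end{equation}
In particular, $\tau_MV$ is an $r$-dimensional space of polynomials. Let $H_M$ be the function associated with it in Proposition \ref{minors}. The Wronskian of $\tau_MV$ has at most $rM$ zeros. For every $a\in\C$, the mean of $|x-a|^{-1}$ over $x\in D(1)$ is at most $2$. So the mean of $H_M$ over $D(1)$ is at most $2rM$.

\medskip\noindent\textbf{Step 2: one singular value.}
Let $1\leq q\leq r$ and $M\geq7N$, and let $x\in D(1)$ be such that $H_M(x)<\infty$. We show that
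\begin{equation}\label{singular}
\sigma_q(x)\geq e^{-14N}\,t^{-4N}-e^{-M},\qquad\text{where } t=1+\frac{H_M(x)}{qJ}.
\end{equation}
Consider the maps $P_0=j_x^r\circ\tau_M:V\to\C^r$ and $P_1=j_x^J\circ\tau_M:V\to\C^J$. The first is invertible, since $x$ is not a zero of the Wronskian of $\tau_MV$. Let $B=P_1P_0^{-1}$. This is a $J\times r$ matrix whose first $r$ rows form the identity. We number its rows and columns from $0$. Its maximal minor with set of rows $I$ is the quotient $\Wr_I(x)/\Wr(x)$ for the space $\tau_MV$.

Take a $q\times q$ minor of $B$, with set of rows $I'$ and set of columns $I''$. Up to sign, it equals the determinant formed by the rows in $I'$ and the rows in $I_0\setminus I''$. If these two sets overlap, it vanishes. Otherwise it is, up to sign, a maximal minor whose set $I$ is obtained from $I_0$ by replacing at most $q$ elements. In that case $s=|\lambda(I)|\leq qJ$, and by Proposition \ref{minors} the modulus of the minor is at most
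$$\frac{H_M(x)^s}{s!}\leq t^s\,e^{H_M(x)/t}\leq(et)^{qJ}.$$

The product of the $q$ largest singular values of $B$ is the operator norm of $\Lambda^qB$. This matrix has at most $4^J$ entries, which are the minors just estimated, so its norm is at most $2^J(et)^{qJ}$. Hence the $q$-th largest singular value of $B$ is at most $(2et)^J\leq e^{7N}t^{4N}$. There is therefore a subspace of $V$ of dimension $r-q+1$ on which
$$|P_1f|\leq e^{7N}t^{4N}|P_0f|.$$
On this subspace, \eqref{trunc} gives
$$|j_x^rf|\geq|P_0f|-e^{-M}|f|\geq\big(e^{-14N}t^{-4N}-e^{-M}\big)|f|.$$
The min--max principle now yields \eqref{singular}.

\medskip\noindent\textbf{Step 3: choice of the point.}
For $i\geq0$, set $M_i=40(i+1)N$. By Markov's inequality, the set where $H_{M_i}>2^{i+3}rM_i$ occupies a proportion at most $2^{-i-2}$ of $D(1)$. These proportions add up to $1/2$. We may thus fix $x\in D(1)$ such that $H_{M_i}(x)\leq2^{i+3}rM_i$ for every $i\geq0$.

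Given $q$, define $i=i(q)$ by $2^i\leq r/q<2^{i+1}$, and apply \eqref{singular} with $M=M_i$. We have
$$t\leq1+40(i+1)4^{i+1}\leq21\cdot8^{i+1}\leq e^{6(i+1)},$$
and so
$$\sigma_q(x)\geq e^{-38(i+1)N}-e^{-40(i+1)N}\geq e^{-39(i+1)N}.$$
Finally, $\sum_{q=1}^r(i(q)+1)=\sum_{i\geq0}\lfloor r/2^i\rfloor\leq2r$. Taking the product over $q$, we obtain $|W(x)|\geq e^{-78rN}$.
\end{proof}

\begin{rem}
The order $rN$ cannot be lowered. For $a\geq r$, the span of $z^a,\dots,z^{a+r-1}$ satisfies the hypothesis with $N=2a\log9$, and its Wronskian is $z^{ar}$.
\end{rem}

\subsection{The gradient estimate}

We now return to a linear series on $X$.

\begin{prop}\label{gradient}
Let $L$ be a line bundle of degree $d$ on $X$, and let $V\subset H^0(X,L)$ have dimension $r\geq2$. For every $x\in X_0$,
$$\int_{B(x,3\delta)}\big|\nabla\log\|W_V\|\big|\,dA\leq Crd.$$
\end{prop}

\begin{proof}
We work in a standard chart at $x$. Let $P$ be the monic polynomial whose zeros are the zeros of $s_0$ in $D(11)$, with multiplicity. Its degree is at most $d$. The functions $Ps/s_0$, for $s\in V$, are holomorphic near $D(11)$ and form a space $\widetilde V$ of dimension $r$.

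\medskip\noindent\textbf{Step 1: doubling in $\widetilde V$.}
Let $f=Ps/s_0$ with $\|f\|_1=1$. Denote by $m_t$ the mean over the circle $|z|=t$. For every $\alpha$ of modulus one, with at most one exception, the section $s-\alpha s_0$ is non-zero. Then $f-\alpha P=P(s-\alpha s_0)/s_0$ has at most $d$ zeros in $D(11)$. Since $\|P\|_1\leq12^d$, Jensen's formula gives
$$m_{10}\big(\log|f-\alpha P|\big)\leq m_1\big(\log|f-\alpha P|\big)+d\log10\leq Cd.$$
Averaging over $\alpha$, as in Cartan's identity, we get $m_{10}(\log\max(|f|,|P|))\leq Cd$. Moreover, $m_{10}(\log^+|1/P|)\leq Cd$, since each linear factor of $P$ contributes at most $C$. As
$$\log^+|f|\leq\log\max(|f|,|P|)+\log^+|1/P|,$$
we obtain $m_{10}(\log^+|f|)\leq Cd$. By subharmonicity, $\log\|f\|_9\leq Cd$. Hence Proposition \ref{doubling} applies to $\widetilde V$ with $N=Cd$.

\medskip\noindent\textbf{Step 2: from doubling to the gradient.}
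Let $W$ be the Wronskian of $\widetilde V$, normalized by $\|W\|_8=1$. By Step 1, there is $x_0\in D(1)$ with $-\log|W(x_0)|\leq Crd$. In the interior of $D(x_0,7)$, the Poisson--Jensen formula gives
$$-\log|W|=h+\sum_aG(\cdot,a).$$
Here $h\geq0$ is harmonic, $G\geq0$ is the Green function of this disc, and $a$ runs over the zeros of $W$ in it. Each term $\phi$ on the right satisfies
$$\int_{D(x_0,2)}|\nabla\phi|\leq C\phi(x_0),$$
for the Euclidean gradient and area. Indeed, if $\phi=h$ or if $|a-x_0|\geq3$, this follows from Harnack's inequality. If $|a-x_0|<3$, the integral is at most $C$, while $G(x_0,a)\geq\log(7/3)$. Summing over the terms and using $D(1)\subset D(x_0,2)$, we get $\int_{D(1)}|\nabla\log|W||\leq Crd$.

Up to an additive constant,
$$\log\|W_V\|=\log|W|-r\log|P|-\tfrac12r(r-1)\log\rho.$$
The gradients of the last two terms have $L^1$-norms on $D(1)$ at most $Crd$ and $Cr^2$ respectively. Since $r\leq2d$, and since the hyperbolic and Euclidean metrics are comparable on $D(1)$, the proposition follows.
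\end{proof}

\section{Proofs of the main theorems}\label{proofs}

We first prove an estimate for arbitrary linear series and arbitrary test functions. We use the cells $S_i$ and the functions $\chi_i$ of Proposition \ref{cells}, and we write $\osc_S\phi=\sup_S\phi-\inf_S\phi$.

\begin{thm}\label{series}
Let $L$ be a line bundle of degree $d$ on $X$, and let $V\subset H^0(X,L)$ have dimension $r\geq2$. For every bounded Borel function $\phi:X\to\R$,
$$\left|\frac1{\deg R_V}\int_X\phi\,dR_V-\int_X\phi\,d\mu_X\right|\leq\frac{Cd}{rg}\sum_i\osc_{S_i}\phi.$$
\end{thm}

\begin{proof}
Set $o_i=\osc_{S_i}\phi$. Since $X$ is connected, any two points are joined by a chain of distinct cells, each meeting the next. After adding a constant to $\phi$, we may thus assume that $|\phi|\leq\sum_io_i$.

By Proposition \ref{cells}(c) and Proposition \ref{gradient},
\begin{equation}\label{flux}
\int_X|\nabla\chi_i|\,\big|\nabla\log\|W_V\|\big|\,dA\leq Crd.
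\end{equation}
Proposition \ref{PL} then gives $|\int\chi_i\,d\nu_V|\leq Crd$. The negative part of $\nu_V$ is at most $rE+\frac{r(r-1)}{4\pi}dA$, and this measure gives mass at most $Crd$ to $S_i$. Therefore
\begin{equation}\label{mass}
\int_X\chi_i\,d|\nu_V|\leq Crd.
\end{equation}

Let $c_i$ be a value taken by $\phi$ on $S_i$, and set $\chi=\sum_ic_i\chi_i$. Then $|\phi-\chi|\leq\sum_io_i\chi_i$, so that \eqref{mass} gives
$$\Big|\int_X(\phi-\chi)\,d\nu_V\Big|\leq Crd\sum_io_i.$$
Since $\sum_j\chi_j=1$, we have almost everywhere
$$\nabla\chi=\sum_{i,j}(c_i-c_j)\,\chi_j\nabla\chi_i.$$
Only the pairs with $S_i\cap S_j\neq\emptyset$ contribute, and for these $|c_i-c_j|\leq o_i+o_j$. By Proposition \ref{PL}, inequality \eqref{flux} and Proposition \ref{cells}(b),
$$\Big|\int_X\chi\,d\nu_V\Big|\leq Crd\sum_io_i.$$

By \eqref{plucker}, we have $R_V-(\deg R_V)\mu_X=\nu_V+r(E-d\cdot\mu_X)$. The last term has total variation at most $2rd$. Hence the integral of $\phi$ against $R_V-(\deg R_V)\mu_X$ is at most $Crd\sum_io_i$ in modulus. We conclude by dividing by $\deg R_V\geq r^2g/4$.
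\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
We apply Theorem \ref{series} to $V=H^0(X,K_X)$, for which $d/r\leq2$, and to the indicator function of $Y$. The cells are connected, so this function is constant on every cell which does not meet $\partial Y$. By Proposition \ref{cells}(b), at most $C(b+\ell)$ cells meet $\partial Y$.
\end{proof}

\begin{rem}\label{sharp}
Neither term of the error in Theorem \ref{local} can be dropped, and the factor $1/g$ cannot be improved. On the curve $y^2=x^{2g+2}-1$, the Weierstrass points lie over the $(2g+2)$-th roots of unity. If $Y$ is a union of very small discs around them, then $b=2g+2$, the length $\ell$ is close to $0$, and $\W_X(Y)-\mu_X(Y)$ is close to $1$. The preimage of $\{|x|\neq1\}$ consists of four regular right-angled $(2g+2)$-gons, whose side length $l$ satisfies $\cosh(l/2)\leq\sqrt2$. If $Y$ is one of these open polygons, then $b=1$ and $\ell\leq Cg$, while $\W_X(Y)=0$ and $\mu_X(Y)=1/4$.
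\end{rem}

\begin{proof}[Proof of Theorem \ref{projective}]
Set $a_i=\int_{S_i^\delta}\eta\,dA$. By Proposition \ref{cells}(a), $\sum_ia_i\leq Cn$. We first show that
\begin{equation}\label{diameter}
\diam u(S_i)\leq C\sqrt{a_i}.
\end{equation}
The coarea formula and the Cauchy--Schwarz inequality give
$$\int_0^\delta\operatorname{length}\big(u(\partial S_i^t)\big)\,dt\leq\int_{S_i^\delta}\sqrt\eta\,dA\leq C\sqrt{a_i}.$$
We can therefore fix $t$ such that $u(\partial S_i^t)$ consists of one or two curves of length at most $C\sqrt{a_i}$.

Let $y\in S_i^t$, and suppose that $u(y)$ is at distance $\epsilon>0$ from these curves. In a unitary affine chart centred at $u(y)$, the open ball of radius $\epsilon/2$ is a Euclidean ball of radius $\tan(\epsilon/2)\leq1$. On it, Fubini--Study areas are at least one quarter of Euclidean areas. The part of $S_i^t$ lying over this ball is mapped properly to it, so its image is a closed complex curve passing through the centre. By Lelong's inequality \cite[\S15]{Ch}, such a curve has Euclidean area at least $\pi\tan^2(\epsilon/2)$, in any dimension. Hence $a_i\geq\pi\epsilon^2/16$. The connected set $u(S_i^t)$ is thus covered by two balls of radius $C\sqrt{a_i}$, which proves \eqref{diameter}.

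Let $\varphi$ be a $1$-Lipschitz function on $\CP^m$. Since there are at most $Cg$ cells,
$$\sum_i\osc_{S_i}(\varphi\circ u)\leq C\sum_i\sqrt{a_i}\leq C\sqrt{ng}.$$
For every $k\geq1$, the series $V_k=H^0(X,K_X^k)$ has $d/r\leq2$, by the Riemann--Roch theorem. Theorem \ref{series} therefore gives
\begin{equation}\label{pluri}
\Wass\Big(u_*\frac{R_{V_k}}{\deg R_{V_k}},\,u_*\mu_X\Big)\leq C\sqrt{n/g}.
\end{equation}
For $k=1$, this is the assertion about $\mu_X$. Together with Proposition \ref{curvature}, it gives the assertion about $T_u$. By the theorem of Mumford and Neeman \cite{Ne}, the measures $R_{V_k}/\deg R_{V_k}$ converge weakly to $\beta_X$ as $k\to\infty$. Passing to the limit in \eqref{pluri} and using the triangle inequality, we get the assertion about $\beta_X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{families}]
\emph{Fermat curves.} The genus of $X_k$ is $(k-1)(k-2)/2$. The two projections $[x_0:x_1]$ and $[x_0:x_2]$ have degree $k$ on $X_k$, and all their critical values lie on the unit circle. The curves $X_k$ avoid a fixed neighbourhood of the three coordinate points, so both projections are continuous on a compact set containing all the curves. By Theorem \ref{projective}, every limit of $(\W_{X_k})$ is supported on the torus. Moreover, $\W_{X_k}$ is invariant under multiplication of the coordinates by $k$-th roots of unity. Every limit is therefore invariant under the whole torus, and so it is the Haar measure.

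\medskip\noindent\emph{Random curves.} Fix an embedding $M\subset\CP^m$. For large $k$, the curve $X_k$ is almost surely smooth and connected, of degree $O(k)$ and of genus asymptotic to $k^2c_1(L)^2/2$. Let $u_k$ be its inclusion in $\CP^m$. By Theorem \ref{projective}, it suffices to find the limit of $\mathbb E[T_{u_k}]$.

Gayet and Welschinger \cite[Theorem 3]{GW} proved that, for every Lefschetz pencil $\mathfrak p$ on $M$, the expected empirical measure of the critical points of $\mathfrak p|_{X_k}$ converges weakly to $\omega^2/\int_M\omega^2$. Almost every linear projection restricts to a Lefschetz pencil on $M$. By Remark \ref{crofton}, Fubini's theorem and dominated convergence, $\mathbb E[T_{u_k}]$ has the same limit.

\medskip\noindent\emph{Dynatomic curves.} Let $f_c(z)=z^2+c$, and define polynomials $\Phi_k(c,z)$, monic in $z$, by
$$f_c^{\circ k}(z)-z=\prod_{j\mid k}\Phi_j(c,z).$$
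The affine curve $\{\Phi_k=0\}$ is smooth and irreducible, and its smooth completion $X_k$ has genus $g_k\sim k2^{k-2}$, see \cite{Bo,Mo}. The map $c:X_k\to\CP^1$ has degree $n_k\leq2^k$, so that $n_k/g_k\to0$. By Theorem \ref{projective}, it suffices to find the limit distribution of its critical values.

The map $c$ has $2g_k-2+2n_k\sim k2^{k-1}$ critical points, counted with multiplicity, and fewer than $n_k$ of them lie over $\infty$. The others form the divisor of $\partial_z\Phi_k$ on the affine curve. On this curve, $\partial_z\Phi_k$ divides $(f_c^{\circ k})'(z)-1$. The divisor of finite critical values is therefore at most the divisor of the polynomial
$$\prod_{z:\ \Phi_k(c,z)=0}\big(1-(f_c^{\circ k})'(z)\big)=Q_k(c)^k.$$
Here $Q_k(c)$ is the product, over the cycles of period $k$ of $f_c$, of one minus the multiplier.

The polynomial $Q_k$ has degree asymptotic to $2^{k-1}$, and the empirical measure of its zeros converges to the harmonic measure of the Mandelbrot set. This is a theorem of Bassanelli and Berteloot \cite{BB}; see the main theorem of \cite{BG} for the form used here. The two divisors have asymptotically equal degrees and one dominates the other. Their empirical measures therefore have the same limit.
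\end{proof}

\begin{thebibliography}{99}

\bibitem{Am} O. Amini, \emph{Equidistribution of Weierstrass points on curves over non-Archimedean fields}, arXiv:1412.0926.

\bibitem{AGR} O. Amini, L. Gierczak and H. Richman, \emph{Tropical Weierstrass points and Weierstrass weights}, arXiv:2303.07729.

\bibitem{An} M. Ancona, \emph{Critical points of random branched coverings of the Riemann sphere}, arXiv preprint, 2019.

\bibitem{BB} G. Bassanelli and F. Berteloot, \emph{Distribution of polynomials with cycles of a given multiplier}, Nagoya Math. J. 201 (2011).

\bibitem{Bo} T. Bousch, \emph{Sur quelques probl\`emes de dynamique holomorphe}, thesis, Universit\'e Paris-Sud, 1992.

\bibitem{BG} X. Buff and T. Gauthier, \emph{Quadratic polynomials, multipliers and equidistribution}, Proc. Amer. Math. Soc. 143 (2015); arXiv:1306.2736.

\bibitem{Bu} P. Buser, \emph{Geometry and Spectra of Compact Riemann Surfaces}, Birkh\"auser, 1992.

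\bibitem{Ch} E. M. Chirka, \emph{Complex Analytic Sets}, Kluwer, 1989.

\bibitem{EH} D. Eisenbud and J. Harris, \emph{Existence, decomposition, and limits of certain Weierstrass points}, Invent. Math. 87 (1987).

\bibitem{EXZ} A. Eremenko, Z. Xu and T. Zhang, \emph{The modified Cartan conjecture}, arXiv:2609.23674.

\bibitem{EZ} A. Eremenko and T. Zhang, \emph{Holomorphic curves of finite lower order with few inflection points}, arXiv:2609.38032.

\bibitem{EM} E. Esteves and N. Medeiros, \emph{Limit canonical systems on curves with two components}, Invent. Math. 149 (2002).

\bibitem{GW} D. Gayet and J.-Y. Welschinger, \emph{What is the total Betti number of a random real hypersurface?}, J. Reine Angew. Math. 689 (2014); arXiv:1107.2288.

\bibitem{HL} R. A. Hidalgo and M. Leyton-\'Alvarez, \emph{Weierstrass weight of the hyperosculating points of generalized Fermat curves}, arXiv:1809.05428.

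\bibitem{KP} S. N. Karp and K. Purbhoo, \emph{Universal Pl\"ucker coordinates for the Wronski map and positivity in real Schubert calculus}, arXiv:2309.04645.

\bibitem{Mo} P. Morton, \emph{On certain algebraic curves related to polynomial maps}, Compositio Math. 103 (1996).

\bibitem{Mu} D. Mumford, \emph{Curves and Their Jacobians}, University of Michigan Press, 1975.

\bibitem{Ne} A. Neeman, \emph{The distribution of Weierstrass points on a compact Riemann surface}, Ann. of Math. 120 (1984).

\bibitem{Ol} B. A. Olsen, \emph{On higher order Weierstrass points}, Ann. of Math. 95 (1972).

\bibitem{Ri} D. H. Richman, \emph{The distribution of Weierstrass points on a tropical curve}, arXiv:1809.07920.

\bibitem{Ro} D. E. Rohrlich, \emph{Some remarks on Weierstrass points}, in Number Theory Related to Fermat's Last Theorem, Progr. Math. 26, Birkh\"auser, 1982.

\bibitem{SZZ} B. Shiffman, S. Zelditch and S. Zrebiec, \emph{Overcrowding and hole probabilities for random zeros on complex manifolds}, Indiana Univ. Math. J. 57 (2008).

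\bibitem{To} C. Towse, \emph{Weierstrass points on cyclic covers of the projective line}, Trans. Amer. Math. Soc. 348 (1996).

\end{thebibliography}

\end{document}
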